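\documentclass[twoside,a4paper,11pt,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem*{ithm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LG}{\mathbb{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\tz}{\tilde\zeta}
\newcommand{\tP}{\tilde\Psi}

\begin{document}
\title[Huygens' principle and the conformal wave operator]
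{Huygens' principle and\\ the conformally invariant wave operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Hadamard's problem for self-adjoint wave operators in four
dimensions: if such an operator satisfies Huygens' principle then, on a dense
open set, it is locally equivalent to the wave operator of a plane wave. In
particular this settles the Petrov types I and II. Instead of computing
conformal invariants order by order, we study conjugate points in the
algebraic closure of a null geodesic.
\end{abstract}
\maketitle

\section*{Introduction}

One of the oldest uses of conformal differential invariants is to decide when
waves propagate sharply. A second order operator on a Lorentzian manifold
$(M,g)$, with principal part $\Box_g$, satisfies \emph{Huygens' principle} if
its local fundamental solutions are supported on light cones.
Hadamard~\cite{Had} asked for all such operators, up to \emph{equivalence},
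i.e., up to changes of coordinates and multiplication on either side by
nonvanishing functions. We are concerned with his problem for self-adjoint
operators in four dimensions. Here the potential is forced to be the one which
makes the operator conformally invariant~\cite{Gu2}, so the question is about
\begin{equation*}
P=\Box_g-\tfrac16\,\mathrm{scal}_g
\end{equation*}
and depends only on the conformal structure.

Hadamard's name is attached to the conjecture that the flat wave operator is
the only example. G\"unther~\cite{Gu1} found others, namely the \emph{plane
waves} $2\,du\,dv+h_{ij}(u)\,dx^idx^j$, and it has long been conjectured that
these complete the list in the self-adjoint case; see~\cite{CM1,Gu2} and the
survey~\cite{BSW}. Self-adjointness cannot be dropped, as Czapor and
McLenaghan have shown~\cite{CzM}.

The established approach is through invariant theory. The Taylor coefficients
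of the tail of the fundamental solution give an infinite sequence of
conformally invariant tensors, the \emph{moments}, which all have to vanish.
G\"unther and W\"unsch developed a calculus of curvature-corrected derivatives
in which to write them~\cite{Gu2}. Ricci-corrected differentiation was later
placed in the setting of parabolic geometry by Calderbank, Diemer and
Sou\v cek~\cite{CDS}, who used it to obtain explicit formulae for invariant
operators. The first few moments settle the conjecture for vacuum
metrics~\cite{McL}, and for Weyl tensors of Petrov type N~\cite{CM1},
D~\cite{CM2,MW,Wu} and III~\cite{CMS}. To our knowledge, type II and the
generic type I have remained open. We prove the conjecture in general.

\begin{ithm}
Let $g$ be a smooth Lorentzian metric in dimension four for which $P$
satisfies Huygens' principle. Then the Weyl tensor is everywhere zero or of
type \textup{N}, and near any point where it is nonzero, $g$ is conformal to a
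plane wave.
\end{ithm}

Since flat space is a plane wave, every self-adjoint Huygens operator in four
dimensions is therefore locally equivalent, on a dense open set, to one of
G\"unther's.

Let us describe the idea, which uses all the moments at once. The null
geodesics through a point $x$ form a quadric surface, the \emph{sky} of $x$,
which is Legendrian in the contact manifold of all null geodesics. Huygens'
principle amounts to a rational identity between the jets of the skies of two
points on a null geodesic, with apparent poles when the points are conjugate.
A short geodesic has no conjugate points, but the identity persists on the
Zariski closure of the curve of jets, and there conjugate points do occur.

Cancellation of the poles has strong consequences. Conjugate skies must meet
along a whole conic or line. Each such conic has a distinguished point, and
two conics on one sky can touch only at a distinguished point. When the
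closure is a curve, this forces all the conics through a single point of the
sky, which Liouville's theorem identifies as a fourfold root of the Weyl
tensor. Most of the remaining work concerns the lines.

Several ingredients have precedents. The geometry of complex null geodesics is
taken from LeBrun~\cite{LeB}, and Jacobi curves are studied in~\cite{AZ}. The
degeneracy of caustics is a curved version of Friedlander's theorem that
simple progressive waves have Dupin cyclides as fronts~\cite{Fr}. Cancellation
of complex poles is also the source of the locus conditions for Huygens
potentials in flat spaces of higher dimension~\cite{CFV}. We use the following
two published theorems.
\begin{itemize}
\item[(N)] A metric of type N for which $P$ satisfies Huygens' principle is
locally conformal to a plane wave~\cite{CM1}.
\item[(III)] There is no metric of type III for which $P$ satisfies Huygens'
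principle~\cite{CMS}.
\end{itemize}
The second is needed only at the last step, for metrics with a parallel null
vector field.

The paper is arranged as follows. In sections~\ref{rays}--\ref{tail} we
introduce skies and derive the basic identity, and in section~\ref{conj} we
analyse its poles. Section~\ref{easy} treats two cases in which the closure
gives the answer quickly. The main case, that of algebraic curves, occupies
sections~\ref{alg}--\ref{end}. We comment on the scope of the method in
section~\ref{scope}. Until then we assume that the metric is real-analytic; the
smooth case is reduced to this in Appendix~\ref{smooth}.

\section{Rays, skies and Jacobi curves}\label{rays}

Throughout, $M$ is the complexification of a real-analytic Lorentzian
four-manifold on which $P$ satisfies Huygens' principle and the Weyl tensor is
nonzero. Our aim is to show that the Weyl tensor has type N. By analyticity we
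may shrink $M$ at will. We shall also need germs of holomorphic conformal
four-manifolds with no real structure, which we call \emph{spacetimes}. A
\emph{ray} is a null geodesic, and \emph{generic} means outside a countable
union of proper locally analytic subsets. There are generic real rays.

\subsection{Skies}
The sky $\cS_x\subset\PP T^*_xM$ is the quadric of null covectors. We use
affine coordinates $\zeta,\tz$ on the factors of $\cS_x\cong\PP^1\times\PP^1$.
The Weyl tensor is a pair of binary quartics $\Psi(\zeta),\tP(\tz)$. They are
complex conjugate at real points, and type N means that they are fourth powers.

The local space of rays $N$ is a contact $5$-manifold~\cite{LeB}. Its contact
plane $H$ consists of the Jacobi fields orthogonal to the ray, modulo
tangential ones, and we denote its symplectic form by $\omega$. The rays
through $x$ form a Legendrian surface, which we identify with an open subset
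of $\cS_x$, with tangent plane $L_x\subset H$. As $x$ moves along the ray,
$L_x$ traces the \emph{Jacobi curve} in the Lagrangian Grassmannian $\LG$ of
$H$.

Recall that $\LG$ is a quadric in $\PP^4$ whose points are the contact lines
in $\PP H$. The contact lines through a point $n$ fill the plane $n^\perp$ and
form a line in $\LG$. A tangent hyperplane section of $\LG$ consists of the
contact lines meeting a given one. Any other hyperplane section consists of
the planes $L_1\oplus L_2$, $L_i\subset H_i$, for a symplectic splitting
$H=H_1\oplus H_2$.

\subsection{Charts}\label{charts}
By a \emph{chart} we mean Darboux coordinates $(q^i,p_i,z)$ on $N$, with
contact form $dz-p_i\,dq^i$, in which the skies under consideration are graphs
$z=S(x,q)$, $p_i=S_i(x,q)$. Subscripts denote $q$-derivatives, and we write
$Q,C,F$ for the second, third and fourth derivatives of $S$. Thus $L_x$ is the
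graph of $Q$. The covector $\pi=d_xS$ is the point of $\cS_x$ labelled by $q$.
A dot will denote the derivative along $\pi^\sharp$.

Differentiating $g(\pi,\pi)=0$ twice gives $\dot Q_{ij}=-g(\pi_i,\pi_j)$. So
$\dot Q$ is nondegenerate, its null directions are the rulings of $\cS_x$, and
it is definite on real rays. We define the \emph{amplitude} $a$ by
\begin{equation}\label{amp}
a^4=\det g(\pi_i,\pi_j).
\end{equation}
Since $a^2{*}\pi$ is a constant multiple of the closed form
$\pi\wedge\pi_1\wedge\pi_2$, we have the transport equation
$2\dot a+a\,\Box S=0$.

Let $\cF$ be the bundle of skies, fibred over $N$ with fibre coordinate $s$.
The skies are the integral surfaces of the vector fields
\begin{equation}\label{T}
T_i=\pd_{q^i}+p_i\pd_z+Q_{ij}\pd_{p_j}+\phi_i\pd_s .
\end{equation}
Where $\dot Q$ is nondegenerate, the equations $T_1Q_{2j}=T_2Q_{1j}$ determine
$\phi_1,\phi_2$. Hence \emph{the family of Jacobi curves determines the skies}.

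In a parallel null frame along a ray, the Jacobi equation has the form
\begin{equation}\label{jacobi}
\ddot\xi=\rho\,\xi+\Psi\tilde\xi,\qquad
\ddot{\tilde\xi}=\rho\,\tilde\xi+\tP\xi .
\end{equation}
Its solutions are the sections of $L^*$ defined by elements of $H$, so the
Jacobi curve determines~\eqref{jacobi} up to reparametrization and constant
changes of frame. Put $\varpi=\frac{d}{ds}\log(\Psi/\tP)$ and
$J=\Psi\tP/\varpi^4$. Then $J$ is a conformal symplectic invariant of the
Jacobi curve with a marked point.

\begin{lemma}\label{basic}
\begin{enumerate}
\item A Jacobi curve is a conic if and only if $\Psi$ and $\tP$ vanish along
the ray. If one of them vanishes along the ray, the curve lies in a tangent
hyperplane.
\item The generic Jacobi curve of $M$ lies in no tangent hyperplane.
\item If it lies in no hyperplane at all, and $J$ is constant on skies, then
$M$ has type \textup{N}.
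\end{enumerate}
\end{lemma}
\begin{proof}
(i) All smooth conics in $\LG$ are equivalent, and they occur in flat space.
If $\tP=0$, the solutions with $\tilde\xi=0$ form a Lagrangian plane meeting
every $L_x$.

(ii) If $L_x$ meets a fixed Lagrangian plane in $n$, then
$\dot Q(n,n)=\pm\omega(n,\dot n)=0$. On a real ray the plane is therefore not
real. The curve then lies in two hyperplanes, and is a conic.

(iii) If $\varpi$ vanished identically, \eqref{jacobi} would decouple and the
curve would lie in a hyperplane. So $\Psi\tP=J\varpi^4$ is the fourth power of
a rational function on $\cS_x$.
\end{proof}

\section{The tail as a stationary phase coefficient}\label{tail}

For points $x,y$ put $\Phi=S(y,q)-S(x,q)$ and $A=a(x,q)a(y,q)$. Both points
lie on the ray $q$ precisely when $\Phi=\Phi_i=0$. Let
$\Delta=\det(\Phi_{ij})$, let $G^{ij}$ be the inverse of $\Phi_{ij}$, and set
$\tau_i=G^{jk}\Phi_{ijk}$. We write $[Q]=Q_y-Q_x$, and similarly for other
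quantities. If $\psi$ is the critical value of $\Phi$ and $U=A\Delta^{-1/2}$,
the formal stationary phase expansion~\cite[\S7.7]{Ho} reads
\begin{equation}\label{phase}
\int f(q)A\,e^{ik\Phi}dq\sim \frac{\mathrm{const}}{k}\,e^{ik\psi}U
\Bigl(f+\frac ik(\cD f+Vf)+O(k^{-2})\Bigr),
\end{equation}
where
\begin{align*}
\cD f&=\tfrac12G^{ij}f_{ij}+G^{ij}f_i\bigl(A_j/A-\tfrac12\tau_j\bigr),\\
V&=\tfrac12G^{ij}(A_{ij}-A_i\tau_j)/A-\tfrac18G^{ij}G^{kl}\Phi_{ijkl}
+\tfrac18G^{ij}\tau_i\tau_j
+\tfrac1{12}G^{il}G^{jm}G^{kn}\Phi_{ijk}\Phi_{lmn}.
\end{align*}
We regard $f$ as a function on $\cS_x$.

\begin{prop}\label{V}
Differentiating along the ray in $y$ and in $x$ respectively,
\begin{equation}\label{compat}
\pd_yV=-\tfrac12(Pa/a)(y),\qquad \pd_xV=\tfrac12(Pa/a)(x).
\end{equation}
In particular $V=b(x)+b'(y)$ on each ray.
\end{prop}
\begin{proof}
The amplitude $A$ solves the transport equation for $\Phi$, and $U$ that for
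$\psi$. Applying $P$ to~\eqref{phase} in the variable $y$ we obtain
\begin{equation}\label{PU}
U^{-1}P(Uf)=2\,\pd_y(\cD f+Vf)+f\,Pa/a.
\end{equation}
Let $\sigma$ be half the squared distance from $x$, and $U_0$ the first
Hadamard coefficient. If $y=\exp_x(r\pi^\sharp)$ then
$d\sigma=r\,d\psi$ at $y$, and $rU\to1$ as $r\to0$ by~\eqref{amp}. Hence
$U\delta(\psi)=U_0\delta(\sigma)$, since both amplitudes are transported along
the cone. Hadamard's criterion~\cite{Had,Gu2} says that Huygens' principle
holds if and only if $P$ annihilates this distribution away from $x$, i.e.,
$PU=0$ on the cone. Now take $f=1$ in~\eqref{PU}, and note that $V$ is skew in
$x$ and $y$.
\end{proof}

The operator $\cD$ gives a test for type N.

\begin{prop}\label{test}
Fix $x$, a ray through $x$, and a function $f$ on $\cS_x$. A change of chart
alters the function $y\mapsto\cD f$ only by a constant affine transformation.
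Also $\cD\zeta$ is regular at $y=x$. If $\cD\zeta$ is independent of $y$ for
generic rays through $x$, then $\Psi$ has a fourfold root at $\zeta=\infty$.
\end{prop}
\begin{proof}
Choose a metric in the conformal class whose Ricci tensor vanishes at $x$. Use
normal coordinates $y^\alpha$, and extend $f$ to be homogeneous of degree $0$.
As $U_0=|\det g|^{-1/4}$, computing $P\bigl(fU_0\delta(\sigma)\bigr)$ and
comparing with~\eqref{PU} gives
\begin{equation*}
2\,\pd_y\cD f=\pd_\alpha(g^{\alpha\beta}\pd_\beta f)
=\Box_0f\pm\tfrac1{12}W^{\alpha\beta\gamma\delta}
K_{\alpha\beta}K_{\gamma\delta}f+O(r),
\end{equation*}
where $K_{\alpha\beta}=y_\alpha\pd_\beta-y_\beta\pd_\alpha$ and the sign
depends on conventions. The right hand side does not involve the chart.

The function $\zeta=(y^1+iy^2)/(y^0-y^3)$ solves the flat wave equation. The
$K_{\alpha\beta}$ act on it as M\"obius vector fields $h(\zeta)\pd_\zeta$, and
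$(h\pd_\zeta)^2\zeta=\frac12(h^2)'$. So the Weyl term is a nonzero multiple of
$\Psi'(\zeta)$.
\end{proof}

\section{Conjugate points}\label{conj}

We now allow $x$ and $y$ to lie in different spacetimes $M_1$ and $M_2$, whose
ray spaces are identified by the germ of a contactomorphism. We assume that
their generic Jacobi curves lie in no tangent hyperplane. Then $\Phi$,
$\Delta$, $\cD$ and $V$ are defined on the $7$-manifold $W$ of pairs of points
on a common ray. We write $\pi,\pi'$ for the covectors at $x,y$. A pair is
\emph{conjugate} if $\Delta=0$.

\begin{defn}
The spacetimes are \emph{compatible} if~\eqref{compat} holds.
\end{defn}

For the rest of this section we assume compatibility. Then $V$ \emph{is
holomorphic on} $W$. Indeed, by~\eqref{compat} a polar hypersurface would be
invariant under both flows. There would then be a hypersurface of rays on which
each line of one Jacobi curve meets each line of the other. On such a ray both
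curves are reguli, i.e., conics, and by Lemma~\ref{basic}(i) these rays have
codimension at least two.

Near a pair at which $\Phi_{ij}$ has corank one, the splitting lemma gives
coordinates $(w,m)$ on $q$-space, depending on $(x,y)$, in which
$\Phi=\varphi(x,y,w)+\frac12m^2$. Integrating over $m$ first
in~\eqref{phase}, we find
\begin{equation}\label{oneD}
V=\frac{5\varphi_{www}^2}{24\varphi_{ww}^3}
-\frac{\varphi_{wwww}}{8\varphi_{ww}^2}
-\frac{A_w\varphi_{www}}{2A\varphi_{ww}^2}
+\frac{A_{ww}}{2A\varphi_{ww}}+\text{holomorphic terms}.
\end{equation}

\begin{lemma}\label{curve}
At a conjugate pair, the critical point of $\Phi$ is not isolated: the two
skies have a curve in common. In particular, if $L_x\cap L_y=\langle n\rangle$
then
\begin{equation}\label{fold}
C_x(n,n,n)=C_y(n,n,n).
\end{equation}
\end{lemma}
\begin{proof}
Suppose first that the corank is one. Fix $y$, and let $x$ move in a surface
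on which $\varphi,\varphi_w$ are coordinates. The equations
$\varphi=\varphi_w=0$ define a curve $x(w)$, and $dx/dw$ is divisible by
$\varphi_{ww}$. If $\varphi_{ww}\sim cw^r$ along this curve, with $c\neq0$,
then $x(w)-x(0)=O(w^{r+1})$. The leading terms in~\eqref{oneD} may therefore be
computed at $x(0)$, and
\begin{equation*}
V\sim\frac{r(2r+3)}{24\,c}\,w^{-r-2},
\end{equation*}
which is impossible. So $\varphi_{ww}$ vanishes along the curve and $x(w)$ is
constant, as required.

By semicontinuity of fibre dimension, the conclusion extends to limits of pairs
of corank one. This leaves only a component of $\{\Delta=0\}$ on which
$L_x=L_y$. There the Jacobi curves agree on all nearby rays, so the skies agree
by~\S\ref{charts}.
\end{proof}

Let $E$ be a component of $\{\Delta=0\}$ whose generic corank is one, with
kernel $n$. At a generic point it is transverse to both flows, and the
derivatives of $\Delta$ along them are proportional to $\dot Q_x(n,n)$ and
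$\dot Q_y(n,n)$. So these are either both nonzero, and we call $E$
\emph{simple}, or both zero, and we call $E$ \emph{null}.

Near a generic point, $E$ is foliated by the common curves of
Lemma~\ref{curve}, and its image in $M_1\times M_2$ is a $5$-manifold $\Sigma$
submersing onto each factor. Let $X$ and $Y$ be vector fields on $\Sigma$ along
which $y$ and $x$ respectively are constant. We also view them as vectors at
$x$ and $y$. The covectors $(\pi,-\pi')$ of points of the common curve are
conormal to $\Sigma$, and the conormal space projects isomorphically onto both
$X^\perp$ and $Y^\perp$. As $y$ moves along $Y$, the direction of $X$ traces a
curve in $\PP T_xM_1$, with velocity $X'$ say.

\begin{prop}\label{conic}
Let $E$ be simple. At a generic pair the following hold.
\begin{enumerate}
\item The common curve lies in the smooth conic $X^\perp\subset\cS_x$, and the
linear form $\pi(X')$ has a double zero $\nu$ on this conic. Equivalently, the
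line $\langle X,X'\rangle$ touches the null quadric at $\nu$. The same point
$\nu$ is obtained from $M_2$.
\item If $f$ restricts to a M\"obius function on the conic with pole at $\nu$,
then $\cD f$ is regular as $y$ moves along the ray.
\item The identification of ray spaces continues analytically along the whole
conic except for $\nu$, and $\Phi_{ij}$ never has corank two on the common
curve.
\end{enumerate}
\end{prop}
\begin{proof}
The common curve lies in a plane section and is not tangent to a ruling, so
this section is a smooth conic. Choose $w$ to be a projective parameter on it.
Then $\pi=u(w)\pi_0(w)$, with $\pi_0$ quadratic in $w$.

Move $y$ a distance $\eps$ along the ray $w_0$. Up to a constant factor,
$\varphi=\eps\,u(w)(w-w_0)^2+O(\eps^2)$. Substituting in~\eqref{oneD}, with
$fA$ in place of $A$, gives
\begin{equation}\label{polar}
\cD f+Vf=\frac{(f\ell)_{ww}}{4\,\eps\,u\,\ell}+O(1),\qquad \ell=Au^{-3/2}.
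\end{equation}
Taking $f=1$ we see that $\ell$ is linear in $w$.

We now compute $\ell$. The covectors $\pi_w$ and $X^\flat$ are orthogonal in
$\pi^\perp/\pi$, and $|\pi_w|$ is a constant multiple of $u$. So
by~\eqref{amp}, $a(x)^2$ is a constant multiple of $u\,\pi_m(X)$, and likewise
$a(y)^2$ is a constant multiple of $u\,\pi'_m(Y)$. On the other hand
$\pi(X)=0$ and $\Phi_m=0$ on the common curve. Differentiating both equations
along $Y$, we obtain, for any transverse coordinate $m$,
\begin{equation}\label{vv}
\Phi_{mm}\,\pi(X')=\pi_m(X)\,\pi'_m(Y).
\end{equation}
Hence $\ell^2$ is a nonzero multiple of $\pi_0(X')$. This proves (i), and (ii)
follows from~\eqref{polar} because $f\ell$ is linear.

Finally, extend $E$ to the bundle of complete conics in the conormal bundle of
$\Sigma$. It maps to the bundles of skies of $M_1$ and $M_2$, and both maps are
local isomorphisms where $\pi(X')\neq0$. They pull back the tautological
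$1$-forms to the same form, whose characteristic curves are the rays. This
gives the continuation. The right hand side of~\eqref{vv} has no zeros, so
neither has $\Phi_{mm}$.
\end{proof}

We call $X^\perp$ a \emph{focal conic} and $\nu$ its \emph{distinguished
point}.

\begin{prop}\label{line}
Let $E$ be null. Then $\Delta$ vanishes on $E$ to order exactly two, and at a
generic pair the following hold.
\begin{enumerate}
\item The common curve lies in a ruling of each sky, and the identification of
ray spaces continues along this whole line.
\item The corank is two at exactly one point of the line, the \emph{marked
point} $X^\flat=Y^\flat$. Near it there are coordinates in which
\begin{equation}\label{marked}
\Phi=q_1^2q_2,\qquad \dot Q_x\propto q_1(q_2+\kappa q_1),\qquad
\dot Q_y\propto q_1(q_2+\kappa'q_1).
\end{equation}
\item As $y$ moves along $Y$, the marked point moves on $\cS_x$ in the
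direction $(1,2\kappa')$. So this \emph{marked curve} is a ruling if and only
if $\kappa+2\kappa'=0$ along it.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a ray. As $(x,y)$ moves in $E$, the point $n$ traces a Legendrian curve in
$\PP H$, and $\dot n$ lies in neither $L_x$ nor $L_y$, because $\dot Q$ is
nondegenerate. Now fix $y$ and move $x$ by $\eps$. In bases beginning with $n$,
the matrix of $\omega\colon L_x\times L_y\to\mathbb C$ has first entry
$O(\eps^3)$ and off-diagonal entries of exact order $\eps$. So $\Delta$ has
order two.

The common curve is everywhere tangent to a null direction, so it lies in a
ruling. This ruling moves with $y$, so the bundle of complete lines over
$\Sigma$ is locally isomorphic to each bundle of skies, and (i) follows as
before.

Since $X$ is annihilated by all covectors of the line, $X^\flat$ lies on the
line, and $\pi(X)$ vanishes on the two rulings through $X^\flat$. Write
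$\Phi=m^2h$. Moving along $X$ displaces the line within $\cS_y$ with nowhere
zero velocity. Differentiating, we see that $h$ is a unit multiple of
$\pi_m(X)$ on the line, so it has a single simple zero, at $X^\flat$. This
gives (ii).

Moving along $Y$ changes $\Phi$ by $\eps\,\pi'(Y)$, whose quadratic part at the
marked point is proportional to $\dot Q_y$. The Hessian of
$q_1^2q_2+\eps\,q_1(q_2+\kappa'q_1)$ vanishes at $-\frac\eps2(1,2\kappa')$,
while the second ruling of $\cS_x$ has direction $(1,-\kappa)$.
\end{proof}

\begin{lemma}\label{two}
Suppose that $L_x=L_y$ and $[C]\neq0$. Then the binary cubic $[C]$ has a
multiple root, which is null for $\dot Q_x$ and $\dot Q_y$. If $[C]$ also has a
simple root, the pair is a limit of generic marked points.
\end{lemma}
\begin{proof}
By Lemma~\ref{curve}, $\Phi$ has a repeated factor, so $\Phi=m^2h$ with $m$ and
$h$ vanishing to first order. If $[C]=l^3$, move $y$ a distance $\eps$ along
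the ray. The coefficient of $\eps^{-3}$ in $V$ is
$\frac5{24}\dot Q_y^{-1}(l,l)^3$, so the root is null for $y$, and likewise
for $x$.

Otherwise $m,h$ are coordinates. Approach the pair through generic points of a
component of $\{\Delta=0\}$. The nearby functions $\Phi$ have repeated factors.
By Weierstrass preparation they therefore have the form $\tilde m^2\tilde h$,
with $\tilde m,\tilde h$ close to $m,h$. The corank is two where
$\tilde m=\tilde h=0$. By Proposition~\ref{conic}(iii) the component is null,
and this is its marked point. Now use~\eqref{marked}.
\end{proof}

\section{Hyperplanes and transcendental curves}\label{easy}

The polynomials of a given degree which vanish on a Jacobi curve are the
solutions of a linear system depending holomorphically on the ray. So the
Zariski closure $Z\subset\LG$ of the curve has the same Hilbert function for
all generic rays. In this section we treat the cases where $Z$ lies in a
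hyperplane or has dimension at least two.

\begin{prop}\label{hyper}
If the generic Jacobi curve lies in a hyperplane, then $M$ has type
\textup{N}.
\end{prop}
\begin{proof}
By Lemma~\ref{basic}, $H=H_1\oplus H_2$ and $L_x$ splits accordingly. Let $K$
and $k$ be the fields of germs of meromorphic functions on $\cF$ and $N$, and
let $t_i\in K$ be an affine coordinate of $L_x\cap H_i$ in $\PP H_i$. Then
$\Delta$ is a unit multiple of $[t_1][t_2]$. The Jacobi curve is not a conic,
so we may assume that $t_2\notin k(t_1)$. Hence there are two embeddings of $K$
into an algebraically closed field $\Omega$ which agree on $k(t_1)$ but not on
$t_2$.

Taylor expansion turns these embeddings into two formal spacetimes over
$\Omega$ with the same ray space, whose origins form a simple conjugate pair.
The ring $K\otimes_kK$ embeds in the meromorphic functions on
$\cF\times_N\cF$, so $V=b+b'$ holds in $(K\otimes_kK)[\Delta^{-1}]$. Thus $V$
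is regular for the formal pair. The corank one case of Lemma~\ref{curve} and
Proposition~\ref{conic}(i) use only this regularity and operations on Taylor
series, so they apply. We conclude that the line field $L_x\cap H_1$ on $\cS_x$
is tangent to a family of conics $X^\perp$ for which $\langle X,X'\rangle$
touches the quadric.

Since \eqref{jacobi} decouples, this line field is an eigendirection of its
coefficient matrix, namely $\Psi^{-1/2}d\zeta=\pm\tP^{-1/2}d\tz$. Smooth conics
are the graphs of M\"obius maps $\zeta\mapsto\tz$, and any two leaves differ by
the flow of $\eta=\Psi^{1/2}\pd_\zeta$. So $\eta\in\mathfrak{sl}_2$.
Identifying vectors with $2\times2$ matrices, we have $X=X_0\exp t\eta$. The
line $X_0(1+t\eta)$ touches the quadric $\det=0$ only if $\eta$ is nilpotent,
and then $\Psi$ is a fourth power.
\end{proof}

\begin{prop}\label{trans}
If $Z$ has dimension at least two and lies in no hyperplane, then $M$ has type
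\textup{N}.
\end{prop}
\begin{proof}
Fix a generic real ray. Let $\hat Z$ be the Zariski closure of the curve traced
by $Q$, $C$, $F$, $a_i/a$, $a_{ij}/a$, $b$ and $b'$. It is irreducible, it
dominates $Z$, and $V=b+b'$ holds on $\hat Z\times\hat Z$. At pairs of corank
one, the leading pole in~\eqref{oneD} gives~\eqref{fold}. Where $\Delta$ has a
simple zero, the next pole gives $\varphi_{wwww}=0$, i.e.,
\begin{equation}\label{cusp}
[F](n,n,n,n)\,[Q](e,e)=3\,[C](n,n,e)^2
\end{equation}
for any $e$ independent of $n$.

\smallskip\noindent
\emph{Step 1: $C$ is the restriction of a cubic form on $H$.} Through a general
point of $\PP H$ pass at least two lines of $Z$. By~\eqref{fold},
$C(\xi,\xi,\xi)$ is a rational function $c(\xi)$ on $H$. It is homogeneous of
degree three, and polynomial on a general line of $Z$.

Suppose that $c$ has a pole along an irreducible surface $\Pi\subset\PP H$. A
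general line of $Z$ meets $\Pi$ only in points of indeterminacy of $c$. So $Z$
is the surface of contact lines meeting some irreducible curve $B\subset\Pi$,
and $B$ is not a line. No curve lies in $n^\perp$ for all $n\in B$. Hence a
general contact line through a general $n\in B$ meets any given curve at most
in $n$.

Applying this to $B$ and its conjugate, we see that $L_x\cap B$ is real for
real $x$, and so is not null. Thus $B$ is transverse to $n^\perp$, and $\Delta$
has a simple zero on pairs of lines through $n$. Applying it to the
indeterminacy locus, we see that $\Pi$ has multiplicity $\deg\Pi$ along $B$. So
$\Pi$ is a plane $l=0$, spanned by $B$. Therefore $c=f/l^j$, where $j\geq1$ and
$f$ is a form of degree $j+3$ not divisible by $l$.

For the lines through $n$, equation~\eqref{cusp} says that the points
\begin{equation*}
\bigl(Q(e,e),\,C(n,n,e),\,F(n,n,n,n)\bigr)
\end{equation*}
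are pairwise null separated for a nondegenerate ternary form. They are
therefore collinear. This means that on all these lines $c$ agrees to first
order at $n$ with a single affine function $c_1$ on $n^\perp$. So $f-l^jc_1$
has multiplicity at least $j+2$ at $n$ in this plane, and $f|_\Pi$ vanishes to
order $j+2$ along $B$. This is impossible, since $2(j+2)>j+3$.

\smallskip\noindent
\emph{Step 2: the skies are planes.} The cubic $c$ is unique, so it depends
holomorphically on the ray near a generic one. Modify the flat connection of
the chart by this symmetric tensor. We obtain a contact projective structure
on $N$, without contact torsion, for which all skies are totally geodesic. In
dimension five, such a structure is locally isomorphic to the contact
projective space $\PP^5$ if its Weyl tensor $R$ vanishes~\cite{Fox},
\cite[\S4.2.6]{CS}. Here $R$ is the trace-free part of the curvature on $H$,
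and takes values in the irreducible $\mathfrak{sp}(H)$-module of highest weight
$(3,1)$.

The trace terms vanish on Lagrangian planes, so total geodesy gives
$R(\xi,\eta,\xi,\xi)=0$ whenever $\langle\xi,\eta\rangle\in Z$. This expression
is linear in $\eta\in\xi^\perp/\xi$, and for general $\xi$ it vanishes at two
points. So it vanishes for all isotropic pairs, and $R=0$ by irreducibility.
Thus the skies are Legendrian planes in $\PP^5$, and in any affine chart $S$
has degree at most two in $q$.

\smallskip\noindent
\emph{Step 3.} The components of $\pi$ are now quadratic polynomials in $q$
which parametrize a smooth quadric. By unique factorization they are the
products of the members of two pencils of lines. These pencils have one member
$\ell_x$ in common, so $\pi=\ell_x^2\,(1,\zeta)\otimes(1,\tz)$, where
$\ell_x\zeta$ and $\ell_x\tz$ are affine in $q$. By~\eqref{amp}, $a^2$ is a
multiple of $\ell_x$.

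Put $\lambda=d_q\log\ell_x\in L_x^*$. As $C=F=0$, the pole of $V$ is
proportional to $[\lambda](n)^2$, so $[\lambda](n)=0$. The argument of Step~1
shows that $\lambda$ is the restriction of a linear form on $H$; this time
\eqref{cusp} is not needed, because $2(j+1)>j+1$. So for a given ray we can
choose the hyperplane at infinity such that every $\ell_x$ along it is
constant. In this chart $\zeta$ is affine, $\Phi$ is quadratic and $A$ is
constant, so $\cD\zeta=0$. Now apply Proposition~\ref{test}.
\end{proof}

\section{Algebraic Jacobi curves}\label{alg}

From now on, the generic Jacobi curve is an algebraic curve of degree $d$ which
spans $\PP^4$. We denote its normalization by $\Gamma$.

\subsection{Completing the rays}
Over a small neighbourhood $N$ of a generic ray, the curves $\Gamma$ form a
smooth proper family, which we again denote by $\cF\to N$. Call a point of
$\cF$ \emph{interior} if $\det(\pd_sQ)\neq0$ there, and a \emph{boundary point}
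otherwise. The vector fields~\eqref{T} extend meromorphically, and are
holomorphic in the interior.

Near an interior point, the local leaf space carries a generating function
$S$, and $q\mapsto d S$ parametrizes a projective surface with nondegenerate
second fundamental form. By analytic continuation this surface lies in a
quadric. So the leaf space is a spacetime with ray space $N$. By analytic
continuation again, any two such spacetimes are compatible.

\begin{lemma}\label{regular}
After shrinking $N$, the fields $T_i$ are holomorphic and tangent to the
boundary, in any chart in which $Q$ is finite. Moreover $C$ and $a_i/a$ are
holomorphic there.
\end{lemma}
\begin{proof}
The foliation is nonsingular at a generic point of a boundary component $D$.
Let $M'$ be its local leaf space there.

Suppose that $D$ is not invariant. Then the leaf through this point is generic
and meets the interior, so $M'$ is a spacetime. The contact form defines a
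holomorphic map from $\cF$ to the bundle of skies of $M'$. This map takes
fibres to rays, and the map $\Gamma\to\LG$ factors through it. As
$\Gamma\to\LG$ is generically injective, the former map is unramified on the
fibre, and our point is interior. This is a contradiction.

So $D$ is invariant and the leaves are graphs over $q$, which gives the claims
about $T_i$ and $C$. The linear equations $g^{-1}(\pi,\pi)=0$ have a
holomorphic solution on $M'$ which is nondegenerate off $D$. By~\eqref{amp},
$a^4$ is then a unit multiple of a power of the equation of $D$, so
$T_i\log a$ is holomorphic.
\end{proof}

\begin{defn}
A \emph{sheet} at a ray of $M$ is a spacetime, with a germ of identification of
its ray space with that of $M$, whose generic Jacobi curves lie in the closures
of those of $M$.
\end{defn}

The ray here need not be generic. Over generic rays a sheet is a leaf space as
above, so any two sheets at the same ray are compatible, by continuity. The
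results of this section apply to any sheet in place of $M$.

In the frame of $H$ given by initial values at $x$, the Taylor coefficients of
the Jacobi curve are rational functions on $\cS_x$. Hence so are the
coefficients of its equations. This has two consequences for generic $x$.
\begin{itemize}
\item The continuations in Propositions~\ref{conic} and~\ref{line} are again
sheets, since these equations persist along the conic or line.
\item The directions $n$ of the points conjugate to $x$ are algebraic functions
on $\cS_x$. So the vectors $X$ of the focal conics fill an algebraic curve
$\cX\subset\PP T_xM$, possibly reducible or empty, with countably many
exceptions. By a focal conic we always mean a nonexceptional one.
\end{itemize}

A general line of $\Gamma$ contains two null points $o,\tilde o\in\PP H$, which
are complex conjugate at real points. So the same number $m+1$ of lines of
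$\Gamma$ pass through each. Null components exist precisely when $m\geq1$, and
then a generic ruling of \emph{either} family on $\cS_x$ is shared with $m$
other skies.

\begin{lemma}\label{mark}
Suppose that $\kappa\kappa'\neq0$ at a generic marked point of a pair $(x,y)$.
Then $\kappa\neq\kappa'$, and no point $x'$ of a sheet at this ray has
$L_{x'}\cap L_x=\langle\pd_1\rangle$, in the coordinates~\eqref{marked}.
\end{lemma}
\begin{proof}
One of $\kappa+2\kappa'$ and $\kappa'+2\kappa$ is nonzero, say the first. Then
the marked curve on $\cS_x$ is not a ruling. So the second ruling through the
marked point, which is tangent to $r:=q_2+\kappa q_1=0$, is generic. It is
therefore shared with the sky of a point $z$ on a sheet at this ray.

If $L_z\neq L_x$, then~\eqref{fold} for $(x,z)$ and $(y,z)$ shows that
$q_1^2q_2$ vanishes on $r=0$, which is false. So $L_z=L_x$, and $C_z-C_x=r^2l$
for a linear form $l$ independent of $r$. Up to scale,
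\begin{equation*}
C_y-C_z=q_1^2q_2-r^2l.
\end{equation*}
By Lemma~\ref{two}, this cubic is divisible by $q_1^2$ or by
$(q_2+\kappa'q_1)^2$. It is divisible by neither $q_1^2$ nor $r^2$, so
$\kappa\neq\kappa'$.

If $x'$ existed, then~\eqref{fold} would give $l=\beta q_2$. The cubic would be
$q_2(q_1^2-\beta r^2)$, whose only possible repeated factor is $q_2$. This
contradicts $\kappa'\neq0$.
\end{proof}

The next lemma is the heart of the proof.

\begin{lemma}\label{touch}
If two distinct focal conics on $\cS_x$ touch, then the point of contact is the
distinguished point of at least one of them.
\end{lemma}
\begin{proof}
Otherwise, by Proposition~\ref{conic}(iii), the corresponding conjugate points
$y_1,y_2$ lie on sheets at the ray of contact. Two conics on a quadric have
intersection number two. So in suitable coordinates
\begin{equation*}
S(y_1,q)-S(x,q)=u_1q_2^2,\qquad S(y_2,q)-S(x,q)=u_2(q_2-q_1^2)^2,
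\end{equation*}
where $u_1,u_2$ are units. The pair $(y_1,y_2)$ is conjugate, with
$\Phi=u_2(q_2-q_1^2)^2-u_1q_2^2$.

If $u_1(0)\neq u_2(0)$, the critical point of $\Phi$ is isolated, of type
$A_3$. This contradicts Lemma~\ref{curve}.

If $u_1(0)=u_2(0)$, then $L_{y_1}=L_{y_2}$ and $n=\pd_1$ is a simple root of
$[C]$. By Lemma~\ref{two} the pair is a limit of generic marked points. The
direction $n$ is tangent to smooth conics on all three skies, so it is null for
none of them. Hence $\kappa\kappa'\neq0$ at nearby marked points. Also $x$ is a
simple zero of $\Delta(\cdot,y_1)$ on its ray, so these marked points have
conjugate points near $x$. By~\eqref{fold}, the kernel at such a point is the
simple root of $[C]$. This contradicts Lemma~\ref{mark}.
\end{proof}

\begin{thm}\label{nu}
If $\cX$ is nonempty, it is a union of lines touching the null quadric at a
single point $\nu$. Thus the focal conics belong to finitely many pencils of
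conics mutually tangent at $\nu$, and $\nu$ is the distinguished point of all
of them. Moreover $\nu^\perp\subset TM$ is integrable.
\end{thm}
\begin{proof}
Normalize $X$ to have unit length. By Proposition~\ref{conic}, $X'$ is null.
Hence $X''$ is orthogonal to $X$ and $X'$, and it is identically null only if
the component is a line.

Let $\cX_1,\cX_2$ be components of $\cX$, not both equal to the same line. On
the product of their normalizations consider the section
\begin{equation*}
\chi=g(X_1,X_2)^2-g(X_1,X_1)g(X_2,X_2)
\end{equation*}
of $\cO(2,2)$. It vanishes when the two conics touch.

We claim that, apart from the diagonal, $\chi$ vanishes on no curve along which
both $X_1$ and $X_2$ move. On such a curve, by Lemma~\ref{touch}, the chord
would be tangent to $\cX$ at one end, say $X_2=X_1+\mu X_1'$ with $\mu\neq0$.
Then $0=|X_2'|^2=\mu^2|X_1''|^2$. So $\cX_1$ is a line and $\cX_2=\cX_1$, which
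we excluded.

Thus the divisor of $\chi$ consists of fibres and, if $\cX_1=\cX_2$, a multiple
of the diagonal. A fibre $\cX_1\times\{X_0\}$ occurs only if $\cX_1$ lies in
the cone of tangents to the quadric from $X_0$. The only curves with null
velocity on this cone (a plane, if $X_0$ is null) are the lines through $X_0$.

Suppose that $\cX_1=\cX_2$ is not a line. Then there are no fibres, and $\chi$
vanishes to order exactly four on the diagonal. So $\cX_1$ is a conic. All its
tangents touch the section of the quadric by its plane, so it equals that
section. This is absurd, since $X$ is not null.

Hence all components are lines, and any two of them meet, at $X_0$ say. If
$X_0$ were not null, the two lines would span a plane cutting the quadric in a
smooth conic. The second tangent to this conic from $X_1$ would then meet
$\cX_2$ in a moving point, contrary to the claim. So $X_0$ is the point of
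contact of both lines.

Finally, $\nu$ is the distinguished point on both sheets of a simple component.
So the pullbacks of $\nu^\perp$ to $\Sigma$ from the two sides agree. This
hyperplane field has $X$ and $Y$ as Cauchy characteristics, and hence also
$[X,Y]$. These are independent and it has rank four, so it is integrable.
\end{proof}

Being unique, $\nu$ is real at real points.

\begin{prop}\label{shear}
If there are both simple and null components, then the marked points lie on the
rulings through $\nu$, and the set $\pi(\nu)=0$ is a union of rays.
\end{prop}
\begin{proof}
We first show that $\kappa=\kappa'=0$. By Lemma~\ref{mark} it suffices to
exclude $\kappa\neq\kappa'$. In that case $\dot Q_x$ and $\dot Q_y$ are
independent, so marked points are isolated on their rays. As they form a
$5$-manifold, they occur on generic rays.

We claim that if the marked curve on $\cS_x$ is not a ruling, then
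$\kappa'=0$. Suppose first that a focal conic passes through its generic point.
By~\eqref{fold}, the tangent to this conic is a root of $q_1^2q_2$. It is not
null, so it is $\pd_1$ and $\kappa\neq0$. Then $\kappa'=0$ by
Lemma~\ref{mark}.

Otherwise the marked curve is a smooth conic belonging to every pencil of
Theorem~\ref{nu}, so there is only one pencil. Let $n=(1,2\kappa')$ be its
tangent, and let $s_0\in\Gamma$ correspond to $x$. Choose $(s_0,t_0)$ in a
simple component of $\{\Delta=0\}\subset\Gamma\times\Gamma$. Along every simple
component the kernel tends to $n$ as $s\to s_0$.

If $L_{t_0}=L_x$, then for $t$ near $t_0$ the equation $\det(Q_s-Q_t)=0$ has
two roots $s_1,s_2$ near $s_0$. One is simple, hence both are. Their kernels
satisfy $(Q_{s_1}-Q_{s_2})(n_1,n_2)=0$, and in the limit $\dot Q_x(n,n)=0$,
which is false. So $L_{t_0}\cap L_x=\langle n\rangle$. By
Lemma~\ref{regular}, equation~\eqref{fold} extends to $(x,t_0)$ and
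$(y,t_0)$. Hence $n$ is a root of $q_1^2q_2$, and $\kappa'=0$. This proves the
claim.

Thus $\kappa'(\kappa+2\kappa')=0$, and by symmetry
$\kappa(\kappa'+2\kappa)=0$. So $\kappa=\kappa'=0$ after all.

Now the marked curve is a ruling. Both roots of $q_1^2q_2$ are null, so
by~\eqref{fold} no focal conic passes through a generic marked point. Hence
this ruling contains $\nu$. Let $\Pi\subset TM$ be the corresponding field of
totally null planes. The rank three distribution $\langle X,Y,[X,Y]\rangle$ on
$\Sigma$ is the pullback of $\Pi$, and likewise a pullback from the other
sheet. So it is invariant under $X$ and $Y$, and hence integrable. Thus $\Pi$
is integrable, and its leaves, being totally null surfaces, are totally
geodesic. By conjugation the same holds for the other ruling through $\nu$.
\end{proof}

\section{Proof of the theorem}\label{end}

We keep the assumptions of section~\ref{alg}. Since $d\geq4$, the curve
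$\{\Delta=0\}\subset\Gamma\times\Gamma$ has components other than the diagonal,
and there are three cases.

\begin{prop}
If there are no null components, then $M$ has type \textup{N}.
\end{prop}
\begin{proof}
Fix a generic $x$, choose $\zeta$ with its pole at $\nu$, and take a generic
ray through $x$. Then $\cD\zeta$ is a meromorphic function on $\Gamma$. By
Proposition~\ref{test} and Lemma~\ref{regular}, its only possible poles are the
points conjugate to $x$ other than $x$ itself. It is regular there by
Proposition~\ref{conic}(ii) and Theorem~\ref{nu}. So it is constant, and
Proposition~\ref{test} applies.
\end{proof}

\begin{prop}
If there are no simple components, then $M$ has type \textup{N}.
\end{prop}
\begin{proof}
We show that $\Gamma$ is rigid, and apply Lemma~\ref{basic}(iii). By
Proposition~\ref{line}, $d=4m+2$. Let $\cB\subset\PP H$ be the Legendrian curve
traced by $o$ and $\tilde o$, and let $e$ be its degree. No component of $\cB$
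is a line, so none is planar. The plane $o^\perp$ meets $\cB$ at least triply
at $o$, and it contains the second null points of the $m+1$ lines through $o$.
So $e\geq m+4$.

The lines of $\Gamma$ sweep out a surface of degree $d$. Along $\cB$ it has
$m+1$ branches, all tangent to $o^\perp$. A general plane section is birational
to $\Gamma$, so the genus formula gives
\begin{equation*}
(m+4)m(m+1)\leq e\,m(m+1)+\mathrm{genus}(\Gamma)
\leq\tbinom{d-1}{2}=2m(4m+1).
\end{equation*}
Hence $m=1$ or $2$, and equality holds throughout. So $\Gamma=\PP^1$ and
$e=m+4$. Also $\Gamma$ is embedded in $\LG$, since a singular point would
give a further singularity of the plane section.

Now $\Delta$ is a square on $\PP^1\times\PP^1$. Hence so is $\det(\pd_sQ)$,
which is the restriction of $\Delta/(s-t)^2$ to the diagonal. So $o$ and
$\tilde o$ are single-valued on $\Gamma$, and they are exchanged by conjugation
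on real rays. If they have the same image, $m+1$ is even. If not, $e$ is even.

\smallskip\noindent
\emph{The case $m=1$.} Here $o$ is a birational map onto a quintic, and
$\tilde o=o\circ\mu$ for a M\"obius map $\mu$. This map is not an involution,
because $\Gamma$ is embedded. The form $\omega(o(s),o(t))$ has bidegree
$(5,5)$. It vanishes triply on the diagonal, and on the graphs of $\mu^{\pm1}$,
so it is determined by $\mu$. It determines $o$ in turn, up to conformal
symplectic transformations. Therefore the centralizer of $\mu$ acts on the
Jacobi curve, and $J$ is constant along it.

If $\mu$ is not parabolic, the form is $(s-t)^3(s^2-cst+t^2)$ in a suitable
coordinate. Its matrix of coefficients has rank four, so $c=-3$ or $-\frac43$.
Thus $J$ takes only finitely many values, and is constant.

\smallskip\noindent
\emph{The case $m=2$.} Here $\cB$ consists of two twisted cubics, covered by
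maps $f,\tilde f\colon\Gamma\to\PP^1$ of degree three. The pair $(f,\tilde f)$
is birational onto the curve $\omega(o,\tilde o)=0$ of bidegree $(3,3)$. A
critical point of $f$ or $\tilde f$ is a boundary point. There $\pd_sQ$ has
rank one, so $o=\tilde o$ is a common point of the two cubics.

Suppose that the cubics are tangent somewhere. Placing this point at infinity,
they become the $1$-jets of two cubic polynomials in one variable, so they have
at most one further common point. Then $f$ and $\tilde f$ are totally ramified
at the same two points of $\Gamma$, which contradicts birationality.

So all common points are transverse. At such a point the $(3,3)$ curve has a
node. One branch is a simple critical point of $f$, and the other is a simple
critical point of $\tilde f$. Hence there are four common points and eight
boundary points.

Let the common points have parameters $a_i$ and $b_i$ on the two cubics.
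Comparing the values of $\omega$ gives
$(a_i-a_j)^3=c_ic_j(b_i-b_j)^3$ for some constants $c_i$. So the three products
$(a_i-a_j)(a_k-a_l)$, whose sum with suitable signs is zero, agree with the
corresponding products of the $b_i$ up to a common factor and cube roots of
unity. If these roots were all equal, the cubics would coincide. So the
products satisfy a second linear relation, and the cross-ratios take only
finitely many values. They determine the pair of cubics up to finitely many
choices. Therefore $\cF$ is locally a product $N\times\Gamma$, compatibly with
the maps to $\LG$.

By Lemma~\ref{regular}, the derivative along skies of the projection to
$\Gamma$ is a section of $L^*\otimes T\Gamma$ which vanishes at the eight
boundary points. As $\det L=\cO(-10)$, it is a section of $L(4)$. We show that
this bundle has no sections.

Identify $H$ with the binary cubics, so that $o=f^3$. Then $L$ consists of the
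products $f\cdot h$, where $h$ is a quadratic form with $h(f,\sigma)=0$, for
some map $\sigma\colon\Gamma\to\PP^1$. Here $d=9+\deg\sigma$, so
$\deg\sigma=1$. A section of $L(4)$ is such an $h$ depending linearly on $s$.
Then $h(\cdot,\sigma)$ has degree two in $s$ and annihilates $f$, which has
degree three, so it vanishes. Thus $h$ is proportional to $\sigma^2$, which has
degree two, and so $h=0$.

Hence the projection to $\Gamma$ is constant on skies, and so is $J$.
\end{proof}

\begin{prop}
If there are both simple and null components, then $M$ has type \textup{N}.
\end{prop}
\begin{proof}
Let $\lambda_i=T_i\log\pi(\nu)$, which is independent of the scale of the
vector field $\nu$. By Proposition~\ref{shear}, generic rays do not meet the
set $\pi(\nu)=0$ in the interior. Along the boundary we argue as for $a$ in
Lemma~\ref{regular}. So for a fixed contact form, $\lambda$ is a holomorphic
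section of $L^*$ over $\Gamma$. Consider the function
\begin{equation*}
\Theta=G^{ij}[\lambda_i][\lambda_j]
\end{equation*}
on $\Gamma\times\Gamma$. Near a pair of corank one, $\Theta$ is, modulo
holomorphic terms, a unit multiple of $\upsilon^2/\Delta$, where $\upsilon$
restricts to $[\lambda](n)$ on $\{\Delta=0\}$.

On a common conic, $\pi(\nu)$ and $\pi'(\nu)$ both have a double zero at the
distinguished point. On a common line, they both have a simple zero at the
marked point. In either case they are proportional, so $[\lambda](n)=0$. As
$\Delta$ vanishes to order at most two, $\Theta$ has no pole there. It has none
on the diagonal either.

A linear symplectic change of chart alters $\Theta(s,t)$ by a term of the form
$h(s)-h(t)$. So for generic $s,s'$, the function $\Theta(s,t)-\Theta(s',t)$ is
holomorphic for all $t\in\Gamma$. Hence $\pd_s\pd_t\Theta=0$.

Adding to $\lambda$ the restriction of a linear form on $H$ also alters
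$\Theta$ only by a term $h(s)-h(t)$. At a real point $s=0$ of a real ray we may
therefore assume that $\lambda=s^2\mu+O(s^3)$, with $\mu$ real. The leading
term of $\Theta$ is then $\dot Q^{-1}(\mu,\mu)(t-s)(t+s)^2$. As $\dot Q$ is
definite, $\mu=0$. So $\lambda$ solves the Jacobi equation, i.e., it is the
restriction of some $\Lambda\in H^*$.

Extend $\Lambda$ to a $1$-form on $N$ for which $d\Lambda|_H$ is trace-free.
This $2$-form vanishes on every $L_x$, and $\Gamma$ lies in no hyperplane, so
$d\Lambda|_H=0$. On a contact $5$-manifold this forces $d\Lambda=0$. Hence
$\nu$ can be rescaled so that $\pi(\nu)$ is a function on $N$, i.e., so that
$\nu$ is a conformal Killing field. By Theorem~\ref{nu} it is hypersurface
orthogonal, so it is parallel for some metric in the conformal class. This
metric has the form
\begin{equation*}
g=2\,du\,(dv+w_i\,dx^i+w_0\,du)+h_{ij}\,dx^idx^j,
\end{equation*}
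with coefficients independent of $v$. Its Weyl tensor has a double root at
$\nu$, which is at least triple where the Gauss curvature of $h$ vanishes.

Replace $(u,v)$ by $(u_0+\eps u,v/\eps)$ and let $\eps\to0$. The metrics
converge, with all derivatives, to the product $2\,du\,dv+h|_{u=u_0}$, which
therefore satisfies Hadamard's criterion. The Jacobi equation of a product of
surfaces decouples, so by Proposition~\ref{hyper} its Weyl tensor is zero or of
type N. But it has type D wherever $h$ is not flat. So $h$ is flat, and $g$ has
type III or N. The first possibility is excluded by~(III).
\end{proof}

Together with Propositions~\ref{hyper} and~\ref{trans}, these three
propositions show that the Weyl tensor of a real-analytic Huygens metric is
zero or of type N. By Appendix~\ref{smooth} the same holds for smooth metrics,
and the theorem follows from~(N).

\section{Scope of the method}\label{scope}

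Adding lower order terms to $P$ changes the amplitude, but not the leading pole
in~\eqref{oneD}. So the degeneracy of caustics in Lemma~\ref{curve} is a
feature of all scalar Huygens operators in four dimensions. Self-adjointness
enters through the formula~\eqref{amp} for the amplitude, which is what makes
the two zeros of $\pi(X')$ coincide in Proposition~\ref{conic}. We make no
claim about operators which are not self-adjoint, such as those of~\cite{CzM},
or about the equations of Maxwell and Weyl.

The Lorentzian signature is used in two ways: $\Psi$ and $\tP$ are exchanged by
conjugation, and $\dot Q$ is definite on real rays. Finally, the description by
plane waves is asserted only near points where the Weyl tensor is nonzero or
vanishes identically. We have not examined how such regions can be joined
smoothly.

\appendix
\section{Reduction to analytic metrics}\label{smooth}

\begin{prop}
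If the Weyl tensor of some smooth Huygens metric is neither zero nor of type
\textup{N} at some point, then the same is true of some real-analytic Huygens
metric.
\end{prop}
\begin{proof}
The Taylor coefficients of $PU_0$ at the vertex of the light cone are
differential polynomials in the $g_{\alpha\beta}$, divided by powers of
$\det g$. They vanish for a smooth Huygens metric. For an analytic metric,
their identical vanishing is equivalent to Hadamard's criterion. Let $I$ be the
ideal of real differential polynomials which annihilate the Taylor series of
$g$ at the given point. It is a prime differential ideal containing the
numerators of these coefficients. By hypothesis there is a differential
polynomial $h\notin I$ which vanishes whenever the Weyl tensor is zero or of
type N.

Apply Riquier's existence theorem to a characteristic set of $I$, as
in~\cite[Chapters VIII--IX]{Ritt}. This gives an order $k$ and a polynomial
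$h'\notin I$ with the following property. Any $k$-jet which annihilates the
elements of $I$ of order at most $k$, and at which $h'\neq0$, is the jet of a
convergent zero of $I$. The remaining Taylor coefficients are obtained by
rational operations, so this zero can be taken real if the jet is real.

The function field of this variety of $k$-jets embeds in the field of fractions
of $\R[[x^1,\ldots,x^4]]$. The latter has an ordering in which $g$ has
Lorentzian signature. By the Artin--Lang theorem~\cite[\S4.1]{BCR}, the variety
has a real point with Lorentzian signature and $hh'\neq0$.
\end{proof}

\end{document}
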